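# The counting bound in the postage stamp problem is sharp up to a polynomial factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n(h,k)$ be the largest $n$ for which some $k$ positive integers represent each of $1,\dots,n$ as a sum of at most $h$ terms. We prove that the counting bound $n(h,k)+1\le\binom{h+k}{k}$ is sharp up to a factor $\min(h,k)^{O(1)}$, uniformly in $h$ and $k$. This determines the exponential growth rate in Rohrbach's postage stamp problem in every range of the parameters. For fixed $h$ and large $k$ we lose only a factor $O(h\log h)$, and we prove the same bound in the degree–diameter problem for circulant graphs.

## 1. Introduction

The postage stamp problem asks for the size of $n(h,k)$. It goes back to Rohrbach [15] and is Problem C12 in Guy's book [7]. We call the $k$ integers *denominations* and the summands, which may repeat, *stamps*. Put $N(h,k)=n(h,k)+1$. Counting multisets gives $N(h,k)\le\binom{h+k}{k}$.

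### Previous results

Most known lower bounds combine a small example with Mrose's inequality [12],
$$N(h_1+h_2,k_1+k_2)\ge N(h_1,k_1)N(h_2,k_2).$$
They miss the counting bound by a factor exponential in $\min(h,k)$. See [4] for a recent account.

* **The diagonal.** Alter and Barnett [1] showed that $n(k,k)\gg 2.618^k$. Computed examples raise the base. For instance, $n(8,8)=3485$ [3] gives $2.77$. The counting bound has base $4$.

* **Fixed $k$.** The limit $c_k=\lim_{h\to\infty}n(h,k)/(h/k)^k$ exists (Kirfel [9]). The bounds $c_4\ge2.008$ of Mossige and $c_5\ge3.06$ of Kolsdorf (see [7]) lead to $c_k\gg1.25^k$. Rødseth [13] proved $c_k\le (k-1)^{k-1}/(k-1)!=e^{k+o(k)}$.

* **Fixed $h$.** Let $F_h(n)$ be the least $k$ with $n(h,k)\ge n$. For large $h$ and $n\to\infty$, Faust and Tait [6] give
$$(\tfrac12-\epsilon)\sqrt{2\pi e}\;h!\,n\le F_h(n)^h\le\big((\tfrac{\sqrt3}{2}+\epsilon)h\big)^h n .$$

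* **An intermediate range.** Li [10] obtained $F_h(n)\le (h/e+2.32\log\log n+o(h))\,n^{1/h}$ for $n\ge e^{h^2}$. This has the right leading term when $\log\log n=o(h)$, a range in which $k$ is exponentially large in $h$. It covers none of the three cases above, and Li singles out the term $\log\log n$ as the obstacle.

### New results

**Theorem 1.** *There is an absolute constant $C$ such that, for all $h,k\ge1$,*
$$\min(h,k)^{-C}\binom{h+k}{k}\le n(h,k)+1\le\binom{h+k}{k}.$$

By Stirling's formula, this has the following consequences.

1. $n(k,k)=4^k k^{-\Theta(1)}$.
2. $c_k=e^k k^{-\Theta(1)}$.
3. $F_h(n)\le(h/e+O(\log h))\,n^{1/h}$ for all $h\ge2$ and $n\ge1$. The constant $1/e$ is best possible.

For fixed $h$ we obtain an explicit loss. Let $CC(k,h)$ be the largest order of an undirected circulant graph of degree at most $k$ and diameter at most $h$. Define $DCC(k,h)$ likewise for circulant digraphs. Both are at most $(1+o(1))k^h/h!$ as $k\to\infty$. For large $h$ and $k\to\infty$, Bevan, Erskine and Lewis [2] proved the lower bounds $(1.20431\,k/h)^h$ and $(1.27378\,k/h)^h$, respectively. The next theorem replaces both constants by the optimal $e-o(1)$.

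**Theorem 2.** *There is an absolute $c>0$ such that, for each $h\ge2$ and all $k$ sufficiently large in terms of $h$,*
$$\min\{n(h,k),\ CC(k,h),\ DCC(k,h)\}\ \ge\ \frac{c}{h\log h}\cdot\frac{k^h}{h!}.$$

### Method

The starting point is the idea of Marklof and Strömbergsson [11]. The number of summands needed from a generating vector $a$ is governed by the covering radius of a simplex with respect to the lattice of relations of $a$. For random $a$ this lattice behaves like a random lattice, and in high dimension a random lattice has covering radius comparable to the volume bound.

In [11] the generators have comparable sizes, and sums are taken modulo an integer. Here small integers can use only small denominations, so a whole flag of lattices must cover efficiently at once. We therefore choose random denominations on geometrically growing scales. The proof has three steps.

* A count of coincidences replaces the equidistribution theorem of [11]. As for branching random walks, we count only vectors that stay below a linear barrier. This covers a polynomial fraction of each scale (§3).
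* The next $O(\log k)$ scales close the remaining gaps (§4). This adapts Rogers's method of repeatedly squaring the uncovered density [14]. The same denominations serve in both steps.
* A lift based on the Chinese remainder theorem handles $k$ much larger than $h$ (§6). It is in the spirit of concatenation for covering codes [5] and the direct products of [2].

Apart from textbook facts, the only result used without proof is Ingham's theorem on primes in short intervals.

**Conventions.** Intervals are sets of integers, and logarithms are natural. Lists of denominations may contain zeros and repeated values, since deleting these does no harm. In §§2–4 and in Proposition 6, we assume $k\ge k_0$ for a sufficiently large absolute constant $k_0$.

## 2. Parameters and levels

For $\lambda>0$ put
$$\rho=\rho(\lambda)=(1+\lambda)(1+1/\lambda)^\lambda .$$
Then
$$1+\lambda\le\rho\le e(1+\lambda),\qquad 1+1/\lambda\le\rho^{1/\lambda}\le e(1+1/\lambda).\tag{1}$$
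Since $(\log\rho)'=\log(1+1/\lambda)\le1/\lambda$, the ratio $\rho(\lambda)/\lambda$ is nonincreasing.

Write $|x|=\sum_l x_l$. With $\theta=\lambda/(1+\lambda)$ we have $\sum_{x\in\mathbb Z_{\ge0}^d}\theta^{|x|}=(1+\lambda)^d$. Hence
$$\#\{x\in\mathbb Z_{\ge0}^d:|x|\le\lambda d\}\le\rho^d .\tag{2}$$
In particular, $\binom{h+k}{k}\le\rho(h/k)^k$.

The parameter $\lambda$ will be close to $h/k$. Put $\lambda_0=10^{-4}$. The construction has two versions, whose ranges overlap.

**Case A: $1/k\le\lambda\le\lambda_0$.** Let $q$ be the largest integer with $\rho^q\le1/(20\lambda)$. Put $\gamma=\rho^q$ and $s=1$. Here $\rho\le2$ and $\lambda q=\log\gamma/\log\rho^{1/\lambda}$, so (1) gives
$$\frac1{40\lambda}\le\gamma\le\frac1{20\lambda},\qquad \frac12\le\lambda q\le1,\qquad q\ge10\gamma .\tag{3}$$
If also $\lambda^2k\le1$, we call this the *sparse case*.

**Case B: $\lambda\ge\lambda_0/2$.** Let $q$ be the least positive integer with $\rho^q\ge16$. Put $\gamma=\rho^q$ and $s=15\gamma$. Then $q$ is bounded by an absolute constant, and
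$$\rho^{q-1}<16,\qquad \lambda q\le(1+\lambda)^q\le\gamma,\qquad s\le K\lambda\tag{4}$$
for an absolute constant $K$.

In both cases $\gamma\ge16$, $\rho^{q-1}\le k$ and $s\ge\lambda q$. Put
$$\eta_j=\lceil\gamma^j\rceil,\qquad E_j=4(\eta_0+\dots+\eta_j).$$
Then
$$\gamma^j\le\eta_j\le2\gamma^j,\qquad 8\eta_j\le\eta_{j+1}\le2\gamma\eta_j,\qquad 4\gamma^j\le E_j\le9\gamma^j .\tag{5}$$

Fix $J\ge1$ with $qJ\le k$. We shall choose a list $a=(a_1,\dots,a_{qJ})$. For $0\le j<J$, *level $j$* consists of the $q$ entries $a_{qj+t+1}$ with $0\le t<q$. We always require
$$a_{qj+t+1}\in\begin{cases}[t\eta_j,(t+1)\eta_j)&\text{in Case A},\\ [\eta_j,2\eta_j)&\text{in Case B}.\end{cases}$$
A *random level* has its entries independent and uniform in these intervals. There is only one choice for level $0$.

In Case B write $b_j=a_{qj+1}$. By (5),
$$b_0=1,\qquad 4b_{j-1}\le b_j\le4\gamma b_{j-1}.\tag{6}$$

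## 3. Many distinct sums at every scale

For $1\le d\le k$ let
$$\Omega_d=\{x\in\mathbb Z_{\ge0}^d:\ x_1+\dots+x_l\le\lambda l\ \text{ for all }l\le d\}.$$
In the sparse case we also require $x\in\{0,1\}^d$.

**Lemma 3.** $|\Omega_d|\ge\rho^d/k^3$.

*Proof.* Let $u=\lfloor\lambda d\rfloor$. Every nonnegative vector with $|x|\le u$ has a cyclic shift satisfying all the partial sum conditions: start just after an index $l\in[0,d]$ that maximizes $\sum_{i\le l}(x_i-\lambda)$. This is the classical cycle lemma. Thus $|\Omega_d|\ge\binom{d+u}{u}/d$ outside the sparse case.

In the sparse case we get $|\Omega_d|\ge\binom du/d$. There $u^2\le d$, so
$$\binom du\Big/\binom{d+u}{u}\ge\Big(1-\frac{u}{d+1}\Big)^u\ge\frac14 .$$

Let $f(t)=(d+t)\log(d+t)-d\log d-t\log t$. Stirling's formula gives $\binom{d+u}{u}\gg d^{-1/2}e^{f(u)}$, uniformly in $u\ge0$. The function $f$ is increasing and concave, so
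$$f(\lambda d)-f(u)\le f(1)-f(0)\le1+\log(d+1).$$
Since $e^{f(\lambda d)}=\rho^d$, we obtain $|\Omega_d|\gg\rho^d d^{-5/2}$ with an absolute implied constant. The lemma follows because $k\ge k_0$. ∎

For $j<i\le J$, let $\kappa_{i,j}$ count the ordered pairs $x\ne x'$ in $\Omega_{qi}$ such that $\sum_l (x_l-x'_l)a_l=0$ and the last coordinate in which they differ belongs to level $j$. Put
$$\Phi_j=\sum_{j<i\le J}\frac{\kappa_{i,j}}{|\Omega_{qi}|}.$$
This quantity depends only on levels $0,\dots,j$.

**Lemma 4.** *Fix the levels below $j$ arbitrarily, and let level $j$ be random. Then $\mathbb P(\Phi_j>k^5)\le32/k$.*

*Proof.* Fix $i$ and $x\in\Omega_{qi}$. There are at most $k$ choices for the last differing coordinate $l$. By (2), the number of choices for $(x'_1,\dots,x'_{l-1})$ is at most
$$\rho^{l-1}\le\rho^{q-1}\gamma^j\le k\eta_j .$$

We claim that equality of the two sums forces $|x_l-x'_l|\le16k$. If $\lambda\le16$, both coordinates lie in $[0,16k]$. If $\lambda>16$, we are in Case B with $q=1$ and $\lambda\le\gamma$. The entries before $a_l$ are then at most $4\gamma^{j-1}$. So the first $l-1$ coordinates contribute between $0$ and $4k\gamma^j$ to each sum, while $a_l\ge\gamma^j$. This proves the claim.

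Hence at most $32k$ values $x'_l\ne x_l$ need to be considered. Given $x'$ and all entries of $a$ other than $a_l$, at most one of the $\eta_j$ values of $a_l$ makes the sums equal. Therefore $\mathbb E\kappa_{i,j}\le32k^3|\Omega_{qi}|$, and $\mathbb E\Phi_j\le32k^4$. Apply Markov's inequality. ∎

Let $1\le j\le J$, and suppose that $\Phi_0,\dots,\Phi_{j-1}\le k^5$. Put
$$V_j=\Big\{\sum_l x_la_l:\ x\in\Omega_{qj}\Big\}.$$
At most $(1+jk^5)|\Omega_{qj}|$ ordered pairs in $\Omega_{qj}$ have equal sums. Cauchy–Schwarz and Lemma 3 give the first part of
$$|V_j|\ge\frac{\gamma^j}{2k^9},\qquad V_j\subset[0,4k\gamma^j].\tag{7}$$
For the second part, note that each sum has at most $\lambda k$ terms. These are at most $q\eta_{j-1}$ in Case A and at most $2\eta_{j-1}$ in Case B. Now use (3)–(5).

## 4. Closing the gaps

Suppose that the levels below $i$ have been chosen, where $i\ge1$. Define the *defect* $\varepsilon_i(U)$ of a set $U\subset\mathbb Z$ as follows.

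* In Case A, it is the proportion of $W_i=[E_{i-1},E_i)$ that lies outside $U$. Note that $|W_i|=4\eta_i$.
* In Case B, it is the proportion of residue classes modulo $b_{i-1}$ that miss $U\cap[0,3b_{i-1})$.

Whenever (7) holds, there is an integer $z_j$ with
$$|z_j|\le4k\gamma^j,\qquad \varepsilon_j(V_j-z_j)\le1-k^{-11}.\tag{8}$$
To see this, cover $[0,4k\gamma^j]$ by consecutive intervals of length $4\eta_j$ in Case A, or $b_{j-1}$ in Case B. Their total length is at most $5k\gamma^j$. So $V_j$ has density at least $1/(10k^{10})$ in one of them. Translate that interval to $W_j$, or to $[0,b_{j-1})$, respectively.

In Case A, let $D_i$ be the set of entries of level $i$. In Case B, let $D_i$ be the set of sums of at most $s$ stamps from $b_0,\dots,b_i$. In both cases an element of $D_i$ costs at most $s$ stamps. Put $\tau=(4k)^{-k}$.

**Lemma 5.** *Let $1\le i<J$. Fix the levels below $i$ and a set $U\subset\mathbb Z$. Write $\varepsilon=\varepsilon_i(U)$ and $\varepsilon'=\varepsilon_{i+1}(U+D_i)$.*

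*(a) If level $i$ is random, then $\mathbb P(\varepsilon'\le\varepsilon^{3/2})\ge1/160$.*

*(b) If $\varepsilon<\tau$, then for every choice of level $i$ we have $\varepsilon'=0$ and $U+D_i\supset[E_i,E_{i+1})$.*

*Proof.* Put $\delta=1-\varepsilon$. We first show that a random variable $X\ge0$ with
$$\mathbb EX\le\varepsilon^2,\qquad X\ge1-5\delta\tag{9}$$
satisfies $p:=\mathbb P(X\le\varepsilon^{3/2})\ge1/80$. This is trivial for $\varepsilon\in\{0,1\}$. It follows from Markov's inequality for $0<\varepsilon\le1/4$. Otherwise
$$\varepsilon^2\ge p(1-5\delta)+(1-p)\varepsilon^{3/2}\ge\varepsilon^{3/2}-5\delta p,$$
while $\varepsilon^{3/2}-\varepsilon^2=\varepsilon^{3/2}(1-\sqrt\varepsilon)\ge\delta/16$. So again $p\ge1/80$.

**Case A.** Let $S=U\cap W_i$, and let $X$ be the proportion of $W_{i+1}$ outside $S+D_i$. Then $\varepsilon'\le X$. We verify (9).

Put $I_t=[t\eta_i,(t+1)\eta_i)$ and fix $y\in W_{i+1}$. For $w\in W_i$, (3) and (5) give
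$$0<y-w<4\eta_i+4\eta_{i+1}\le q\eta_i .$$
So the disjoint intervals $y-I_t$, for $0\le t<q$, cover $W_i$. Let $\delta_t$ be the density of $S$ in $y-I_t$. Then $\sum_t\delta_t=4\delta$, and
$$\mathbb P(y\notin S+D_i)=\prod_t(1-\delta_t)\le e^{-4\delta}.$$
At least three of these intervals lie inside $W_i$. For three such intervals, the numbers $1-\delta_t$ sum to at most $4\varepsilon$. So the product is also at most $(4\varepsilon/3)^3$.

For $\varepsilon\le2/5$ we have $(4\varepsilon/3)^3\le\varepsilon^2$. For $2/5\le\varepsilon\le1$ we have $e^{-2(1-\varepsilon)}\le\varepsilon$, by convexity and a check of the endpoints. Thus $\mathbb EX\le\varepsilon^2$.

An entry of level $i$ can translate a point of $S$ into $W_{i+1}$ only if it is less than $4\eta_i+4\eta_{i+1}$. There are at most $5+4\eta_{i+1}/\eta_i\le5\eta_{i+1}/\eta_i$ such entries. Each covers at most $|S|=4\eta_i\delta$ points. Hence $1-X\le5\delta$, which proves (a).

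For (b), note that $|W_i|\le8\rho^{qi}\le8\cdot2^k<1/\tau$. So $\varepsilon<\tau$ forces $\varepsilon=0$. Then $\mathbb EX=0$, and therefore $X=0$ for every choice of the level.

**Case B.** Write $b=b_{i-1}$ and $b'=b_i$. Let $Z\subset\mathbb Z/b\mathbb Z$ be the set of classes that miss $U\cap[0,3b)$, so that $|Z|=\varepsilon b$.

Suppose that $y\in[3b,3b')$ has its class outside $Z$. Then $y$ is an element of $U$ plus at most $3b'/b\le12\gamma$ copies of $b$. So $y\in U+D_i$.

For each $v\in[3b,4b)$, the integers $y\in[v,v+b')$ represent all classes modulo $b'$. By (6), both $y$ and $y+b'$ lie in $[3b,3b')$. Hence
$$\varepsilon'b'\le\#\{y\in[v,v+b'):\ y\bmod b\in Z,\ \ (y+b')\bmod b\in Z\}.$$
Averaging over $v$ gives
$$\varepsilon'\le X:=|Z\cap(Z-b')|/b .$$
We always have $X\ge1-2\delta$. If $b'$ were uniform modulo $b$, we would have $\mathbb EX=\varepsilon^2$. So at least $b/80$ residues of $b'$ give $X\le\varepsilon^{3/2}$. Since $\eta_i\ge b$, each residue occurs with probability at least $1/(2b)$. This proves (a).

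For (b), every integer in $[0,b)$ has a greedy expansion $\sum_{l<i-1}x_lb_l$ with $0\le x_l<4\gamma$, by (6). Split $[0,4\gamma)$ into at most $4k$ intervals, each with at most $\lceil\gamma/k\rceil$ integers. This splits the digit vectors into at most $(4k)^k$ boxes. One box contains the expansions of at least $\tau b$ integers.

Subtract the least corner of this box from those expansions. We get a set $Y\subset[0,b)$ with $|Y|\ge\tau b>|Z|$. Each element of $Y$ costs at most $k(\lceil\gamma/k\rceil-1)\le\gamma$ stamps. No translate of $-Y$ lies in $Z$ modulo $b$. Therefore $(U+Y)\cap[0,4b)$ meets every class modulo $b$.

Now take $y\in[4b,E_{i+1})$. Subtract at most $E_{i+1}/b'\le9\gamma$ copies of $b'$ to land in $[4b,4b+b')$. Then subtract at most $4+4\gamma\le5\gamma$ copies of $b$ to land in $U+Y$. Including the element of $Y$, we have used at most $15\gamma=s$ stamps. Thus
$$U+D_i\supset[4b,E_{i+1}).$$
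This interval contains both $[E_i,E_{i+1})$ and $[b',2b')$, which proves (b). ∎

## 5. A loss polynomial in $k$

Put $r=\lceil40\log k\rceil$. Then
$$(1-k^{-11})^{(3/2)^r}<\tau,\qquad \gamma^r\ge4k .\tag{10}$$

**Proposition 6.** *The levels can be chosen so that every integer in $[0,\gamma^J)$ is a sum of at most*
$$H=\lambda qJ+(2r+1)(s-\lambda q)$$
*stamps. In the sparse case no entry of the list needs to be used twice.*

*Proof.* **Choice of the levels.** We choose them in increasing order. Let $j\le J$ be a positive multiple of $r$. Once the levels below $j$ are fixed, take $z_j$ as in (8). As further levels are chosen, define
$$U_{j,j}=V_j-z_j,\qquad U_{j,i+1}=U_{j,i}+D_i\quad(j\le i<J).$$
When choosing level $i$ we impose two conditions:

* $\Phi_i\le k^5$;
* if $i\ge r$, then $\varepsilon_{i+1}(U_{j,i+1})\le\varepsilon_i(U_{j,i})^{3/2}$ for the single value $j=r\lfloor i/r\rfloor$.

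Since $32/k<1/160$, Lemmas 4 and 5(a) show that both conditions can be met, whatever the earlier choices were. The first condition ensures that (7) and (8) are available when needed.

**The interval supplied by $j$.** Let $j$ be a positive multiple of $r$ with $j+r<J$. By (8) and (10), $\varepsilon_{j+r}(U_{j,j+r})<\tau$. Repeated use of Lemma 5(b) gives
$$U_{j,i}\supset[E_{i-1},E_i)\qquad(j+r<i\le J).$$
An element of $z_j+U_{j,i}=V_j+D_j+\dots+D_{i-1}$ costs at most
$$\lambda qj+(i-j)s=\lambda qi+(i-j)(s-\lambda q)$$
stamps. This is at most $H$ when $i\le i(j):=\min(J,j+2r+1)$. So $H$ stamps suffice on $z_j+[E_{j+r},E_{i(j)})$. Since $|z_j|\le\gamma^{j+r}$, they suffice on
$$[10\gamma^{j+r},\,3\gamma^{i(j)}).\tag{11}$$

**The initial interval.** Each element of $U_{0,1}=[0,E_1)$ costs at most $s$ stamps from level $0$. In Case A this holds because level $0$ is $0,1,\dots,q-1$ and $E_1\le q$. In Case B it holds because $b_0=1$ and $E_1\le s$.

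Also $\varepsilon_1(U_{0,1})=0$. Put $U_{0,i+1}=U_{0,i}+D_i$. By Lemma 5(b), every integer in $[0,E_{i(0)})$ costs at most $i(0)s\le H$ stamps, where $i(0)=\min(J,2r+1)$.

**Joining the intervals.** Let $j\ge0$ be a multiple of $r$ with $i(j)<J$. Then (11) is available for $j+r$, and it starts at $10\gamma^{j+2r}$. The interval for $j$ extends at least to $3\gamma^{j+2r+1}$, which is larger. So there is no gap. Continuing until $i(j)=J$ covers $[0,\gamma^J)$.

In the sparse case, an element of $V_j$ uses distinct entries from the levels below $j$, and each $D_i$ contributes one entry of level $i$. The initial interval also uses one entry per level. This proves the last assertion. ∎

**Proposition 7.** *There is an absolute $C_1$ such that*
$$N(h,k)\ge k^{-C_1}\binom{h+k}{k}\qquad(h\ge1,\ k\ge2).$$
*If $k\ge\max(k_0,h^2)$, this bound is achieved by a list of $k$ nonnegative integers with no entry used twice in a sum.*

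*Proof.* Expansion in base $1+\lfloor h/k\rfloor$ gives
$$N(h,k)\ge(1+\lfloor h/k\rfloor)^k\ge k^{-k}(h+1)^k\ge k^{-k}\binom{h+k}{k}.$$
(The first inequality is trivial if $h<k$.) This settles $k<k_0$. Now let $k\ge k_0$.

Suppose that $h/k\le\lambda_0$. Use Case A with $\lambda=h/k$ and
$$J=\Big\lfloor\frac{h-(2r+1)(1-\lambda q)}{\lambda q}\Big\rfloor .$$
Then $qJ\le k$ and $H\le h$, so $N(h,k)\ge\gamma^J$ by Proposition 6. This last inequality is trivial if $J\le0$. Moreover
$$k-qJ\le q+(2r+1)(1/\lambda-q).$$
By (1) and (3),
$$\rho^k/\gamma^J\le\gamma\,(\rho^{1/\lambda}/\gamma)^{2r+1}\le k\,(80e)^{2r+1}=k^{O(1)}.$$
Now apply (2). If $k\ge\max(k_0,h^2)$, then $h/k\le\lambda_0$ and we are in the sparse case. Padding the list with zeros gives the second assertion.

Suppose that $h/k>\lambda_0$. Use Case B with
$$\lambda=\frac{h}{k+(2r+1)K}\ge\frac{\lambda_0}2,\qquad J=\lfloor k/q\rfloor .$$
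By (4), $H\le\lambda k+(2r+1)K\lambda=h$. Since $\rho(\lambda)/\lambda$ is nonincreasing,
$$N(h,k)\ge\gamma^J\ge\frac{\rho(\lambda)^k}{16}\ge\frac{\rho(h/k)^k}{16}\Big(\frac{\lambda k}{h}\Big)^k\ge\frac{e^{-(2r+1)K}}{16}\binom{h+k}{k}.$$
The loss is again $k^{O(1)}$. ∎

## 6. The lift, and the proof of Theorem 1

It remains to treat $k$ much larger than $h$. We replace each denomination of a small basis by about $Q$ new ones, and multiply the range by $Q^h$.

Let $h\ge2$ and $Q\ge h$ be integers, and put $M=Q^h$. For a prime $p$ put
$$G(p)=\{\lfloor\xi M/p\rfloor:\ 0\le\xi<p\}\subset[0,M).$$

**Lemma 8.** *Let $p_1,\dots,p_{h-1}\ge Q$ be distinct primes, and let $\sigma_1,\dots,\sigma_{h-1}\in\{\pm1\}$. Every integer $y$ satisfies*
$$y\equiv t+\sum_i\sigma_i\beta_i\pmod M$$
*for some $t\in[0,2Q)$ and $\beta_i\in G(p_i)$.*

*Proof.* Let $\Pi=\prod_i p_i\ge Q^{h-1}$, and let $\nu$ be the number of negative signs. By the Chinese remainder theorem, the sums $\sum_i\sigma_i\xi_i/p_i$ with $0\le\xi_i<p_i$ run over all multiples of $1/\Pi$ modulo $1$. Hence
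$$y-\nu\equiv u+\sum_i\sigma_i\xi_iM/p_i\pmod M$$
for some $\xi_i$ and some real $u$ with $0\le u<M/\Pi\le Q$. Put
$$\beta_i=\lfloor\xi_iM/p_i\rfloor,\qquad t=u+\nu+\sum_i\sigma_i(\xi_iM/p_i-\beta_i).$$
The required congruence holds, so $t$ is an integer. Finally, $0\le t<Q+h-1<2Q$. ∎

Ingham [8] proved that $\pi(x+x^\theta)-\pi(x)\sim x^\theta/\log x$ for each fixed $\theta$ with $5/8<\theta<1$. We use only this consequence: for all sufficiently large $Q$,
$$[Q,\,Q+Q^{3/4}]\ \text{ contains at least }Q^{1/2}\text{ primes.}\tag{12}$$

*Proof of Theorem 1.* If $\min(h,k)=1$, the counting bound is attained. Let $h,k\ge2$, and put $m=\max(k_0,h^2)$, so that $m\le h^{O(1)}$. If $k<m^4$, then $k\le\min(h,k)^{O(1)}$ and Proposition 7 suffices. So assume $k\ge m^4$, and put
$$Q=\Big\lfloor\frac{k}{m(1+7/h)}\Big\rfloor\ge4m^2 .$$
Since $Q\ge h^4$, (12) provides distinct primes $p_1,\dots,p_{m+h-1}$ in $[Q,(1+1/h)Q]$.

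Apply the second part of Proposition 7 to the pair $(h-1,m)$, and append $h-1$ zeros. We get a list $a_1,\dots,a_{m+h-1}$ and an integer
$$R\ge m^{-C_1}\,\frac{m^{h-1}}{(h-1)!}$$
with the following property: each $v\in[0,R)$ equals $\sum_{i\in I}a_i$ for a set $I$ of exactly $h-1$ indices.

Take as denominations the nonzero elements of these sets:

1. $Ma_i+G(p_i)$, for $1\le i\le m+h-1$;
2. $\{t+wM:\ 0\le t<2Q,\ 0\le w\le h\}$;
3. $\{t(2Q)^l:\ 0\le t<2Q,\ 0\le l<h\}$.

Their number is at most
$$(m+h-1)(1+1/h)Q+5hQ\le Qm(1+7/h)\le k .$$

The third set represents all of $[0,(2Q)^h)$ with at most $h$ stamps. This interval contains $[0,hM)$.

Next let $y=(h+v)M+y_0$, with $v\in[0,R)$ and $y_0\in[0,M)$. Choose $I$ for $v$ as above. Lemma 8, with all signs positive, gives
$$t+\sum_{i\in I}\beta_i=y_0+wM .$$
Here $0\le w<h$, because all $h$ terms on the left lie in $[0,M)$. Then
$$y=\big(t+(h-w)M\big)+\sum_{i\in I}(Ma_i+\beta_i)$$
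is a sum of at most $h$ stamps. Thus $N(h,k)\ge RQ^h$.

Since $Q\ge h$, we have $Q\ge k/\big(m(1+7/h)(1+1/h)\big)$. Hence $Q^h\ge e^{-8}(k/m)^h$. Also $\binom{h+k}{k}\le e\,k^h/h!$, because $k\ge h^2$. Therefore
$$N(h,k)\ge e^{-8}m^{-C_1-1}\frac{k^h}{h!}\ge e^{-9}m^{-C_1-1}\binom{h+k}{k}.$$
As $h\ge2$, the loss is $h^{O(1)}$. ∎

## 7. Proof of Theorem 2

All implied constants are absolute unless indicated otherwise.

**Circulant graphs and digraphs.** Put $\omega=1$ in the directed case and $\omega=2$ in the undirected case. Let $m=h^2\lceil\log h\rceil$. Let $\mathcal F\subset\mathbb Z^m$ consist of the vectors with exactly $h-1$ nonzero coordinates, each equal to $1$ if $\omega=1$ and to $\pm1$ if $\omega=2$. Then
$$|\mathcal F|=\omega^{h-1}\binom m{h-1}\ge\frac{(\omega m)^{h-1}}{2(h-1)!}.$$

Choose a prime $P$ with $|\mathcal F|\le P\le2|\mathcal F|$. It is odd, so the vectors of $\mathcal F$ are distinct modulo $P$. For uniform $a\in(\mathbb Z/P\mathbb Z)^m$, the expected number of pairs $(x,x')\in\mathcal F^2$ with $x\cdot a=x'\cdot a$ is at most
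$$|\mathcal F|+|\mathcal F|^2/P\le2|\mathcal F| .$$
By Cauchy–Schwarz, we can fix $a$ so that $V=\{x\cdot a:x\in\mathcal F\}$ has at least $|\mathcal F|/2\ge P/4$ elements.

Take $\lfloor4\log P\rfloor+1$ independent random translates of $V$. The expected number of uncovered points is less than $1$. So there is a set $T$ with
$$V+T=\mathbb Z/P\mathbb Z,\qquad |T|=O(h\log h)=O(m/h).$$

Let $Q$ be large in terms of $h$ and not divisible by $P$, and put $M=Q^h$. By (12), choose distinct primes $p_1,\dots,p_m\in[Q,(1+1/h)Q]$. In the cyclic group $\mathbb Z/M\mathbb Z\times\mathbb Z/P\mathbb Z$, take as generators the nonzero elements of
$$\big([0,2Q)\times T\big)\ \cup\ \bigcup_{i=1}^m\big(G(p_i)\times\{a_i\}\big),$$
together with their negatives if $\omega=2$. There are at most $\omega Qm(1+C_2/h)$ generators, with $C_2$ absolute.

Given a group element $(y,v)$, write $v=v_0+x\cdot a$ with $v_0\in T$ and $x\in\mathcal F$. Apply Lemma 8 to $y$, using the support and the signs of $x$. This gives
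$$(y,v)=(t,v_0)+\sum_{i:\,x_i\ne0}x_i\,(\beta_i,a_i).$$
So the diameter is at most $h$.

For large $k$, take the largest admissible $Q$ with $\omega Qm(1+C_2/h)\le k$. The order of the graph is then
$$PQ^h\gg\frac{(\omega m)^{h-1}}{(h-1)!}\Big(\frac{k}{\omega m}\Big)^h=\frac{h}{\omega m}\cdot\frac{k^h}{h!}\gg\frac1{h\log h}\cdot\frac{k^h}{h!}.$$

**Postage stamps.** For $h=2$ the claim follows from Theorem 1. For $h\ge3$ we pass from a cyclic group to an interval, as in [10] and [6].

Use the digraph just constructed with diameter at most $h-1$ and degree at most $\lfloor(1-2/h)k\rfloor$. Its order $L$ satisfies
$$\frac{k^{h-1}}{(h-1)!\,h\log h}\ll L\le(k+1)^{h-1}.$$
Identify its group with $\mathbb Z/L\mathbb Z$. Take as denominations the representatives of its generators in $[0,L)$, and the multiples $L,2L,\dots,\lfloor k/h\rfloor L$.

Each $y\in[hL,\lfloor k/h\rfloor L]$ is congruent modulo $L$ to a sum of at most $h-1$ of the representatives. That sum is less than $hL$. So one of the listed multiples of $L$ completes it to $y$.

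The interval $[0,hL)$ is covered by expansion in base $\lceil(hL)^{1/h}\rceil$. This needs $O_h(k^{1-1/h})$ further denominations, which is at most $k/h$ for large $k$. In total we have used at most $k$ denominations, and
$$n(h,k)\ge\lfloor k/h\rfloor L\gg\frac1{h\log h}\cdot\frac{k^h}{h!}.\qquad∎$$

## 8. What remains open

We have not optimized $C$, and we claim no new records for particular small values of $h$ or $k$. In particular, the asymptotic constant for $h=2$ is not determined here. We also do not know whether the ratio $\binom{h+k}{k}/N(h,k)$ is bounded.
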